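\documentclass{amsart}
\usepackage{amsfonts,amsthm,amsmath,amssymb}
\usepackage[utf8]{inputenc}
\usepackage[a4paper]{geometry}
\usepackage{enumerate}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\bm}{\mathbf{m}}
\newcommand{\EM}{\mathsf{H}}
\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator*{\hocolim}{hocolim}

\title{Stable splitting and torsion in the lattice cohomology of plumbed 3-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

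\begin{abstract}
The normalized Seiberg--Witten invariant of a negative definite plumbed rational homology sphere is categorified by lattice cohomology, the cohomology of an increasing sequence of cubical complexes $S_n$. We determine, away from the primes $2$ and $3$, the stable homotopy types from which these complexes are built. For every plumbing tree, after inverting $6$, each $S_n$ splits stably into spheres and Moore spaces, and the lattice chain complex determines the filtered stable homotopy type. Conversely, every finite abelian group is a direct summand of the lattice cohomology of a normal surface singularity whose link is an integral homology sphere. In particular, lattice cohomology is not always torsion free.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{}
This article studies the spaces which lie behind the Seiberg--Witten invariant of the link of a normal surface singularity. L\'aszl\'o and Szil\'agyi \cite{LSz} obtained this invariant as the sum of the coefficients of a polynomial, computed by Euclidean division from the zeta-function of the link. The question which closes their article was settled in \cite{LNN}. A finer refinement is N\'emethi's lattice cohomology \cite{Nlat}, which exhibits the normalized invariant as the Euler characteristic of a sequence of finite cubical complexes \cite{NJEMS}.

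We ask what these complexes can be, and we answer the question stably, away from two primes. Their torsion is subject to no restriction, and it is the only thing which distinguishes them from wedges of spheres.

\subsection{}\label{ss:def}
Let $\Gamma$ be a connected negative definite plumbing tree with vertex set $\cV$ and all genera zero, and let $M$ be the associated rational homology sphere. Let $L=\Z\langle E_v\rangle_{v\in\cV}$ be its intersection lattice. For a characteristic element $k$ of the dual lattice set $\chi_k(l):=-(l,l+k)/2$. We omit $k$ if it is the canonical class.

The basis $\{E_v\}$ divides $L\otimes\R$ into unit cubes. Let $S_n=S_n(\Gamma,k)$ be the union of those cubes on all of whose vertices $\chi_k\leq n$. The \emph{lattice cohomology} and the \emph{lattice chain complex} are
$$
\bH^q(\Gamma,k):=\bigoplus_{n\in\Z}H^q(S_n,\Z),\qquad
\mathbf{C}(\Gamma,k):=\bigoplus_{n\in\Z}C_*(S_n,\Z).
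$$
Both are graded $\Z[U]$-modules, with $U$ induced by the inclusions $S_n\subset S_{n+1}$. Up to a shift of $n$, the lattice cohomology depends only on $M$ and the $spin^c$-structure $[k]$.

\subsection{}
For almost rational graphs $\bH^q$ vanishes for $q>0$ \cite{Nlat}. In general it vanishes when $q$ is positive and at least the number of bad vertices \cite{Nex,LN}. Zemke \cite{Zemke} identified lattice homology with Heegaard Floer homology over the field $\mathbb{F}_2$. The filtered homotopy type of $\{S_n\}$ has been studied by Niemi-Colvin \cite{NC}. Dai, Sasahira and Stoffregen \cite{DSS} built a spectrum from the same weighted cubes, and identified it with the Seiberg--Witten Floer spectrum for almost rational graphs.

These works leave two basic problems. One is whether $\bH^*$ can have $\Z$-torsion, which goes back to N\'emethi's first articles on the subject (cf.\ \cite{Nlat,Nex}). The other is how much the spaces $S_n$ know beyond their chain complexes. To our knowledge there was no example of torsion in $\bH^*(\Gamma,k)$, and no restriction on the stable homotopy type of $S_n$ valid for all trees and all $n$.

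\subsection{Stable splitting}
Set $\Lambda:=\Z[1/6]$. For a complex $X$ we denote by $\bS[X]$ the suspension spectrum of $X$ with a disjoint base point, with $6$ inverted.

\begin{thm}\label{thm:split}
Let $(\Gamma,k)$ be any pair as in \ref{ss:def}.
\begin{enumerate}[(i)]
\item For every $n$, the spectrum $\bS[S_n]$ is a finite wedge of spheres and Moore spectra. In particular, the Steenrod powers $P^i$, $i>0$, vanish on $H^*(S_n,\mathbb{F}_p)$ for every prime $p\geq5$.
\item Let $(\Gamma',k')$ be another pair. Every homotopy equivalence $\mathbf{C}(\Gamma,k)\otimes\Lambda\simeq\mathbf{C}(\Gamma',k')\otimes\Lambda$ of complexes of graded $\Lambda[U]$-modules is induced by an equivalence of the filtered spectra $\{\bS[S_n(\Gamma,k)]\}_n$ and $\{\bS[S_n(\Gamma',k')]\}_n$.
\end{enumerate}
\end{thm}

Any finite complex splits in this way after inverting all primes up to a bound which grows with its dimension. Here the same two primes suffice for all graphs, although the $S_n$ can have homology in arbitrarily many degrees. For example, no suspension of $\mathbb{CP}^5$ is a retract of any $S_n$.

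The proof plays the gap in the stable homotopy groups of spheres against a bound on global dimension. This idea comes from the algebraicity theorems of Franke \cite{Franke} and Patchkoria--Pstr\k{a}gowski \cite{PP}. We apply it at each vertex of the tree, which keeps the bound independent of $\Gamma$.

\subsection{Torsion}
For the converse we use the surgery manifolds considered in \cite{NR,BodN,LSz}.

\begin{thm}\label{thm:tors}
Let $G$ be a finite abelian group and let $q\geq3$. There is a connected sum $K$ of algebraic knots such that $G$ is a direct summand of $\bH^q(S^3_{-1}(K))$, and also of $HF^+(S^3_{-1}(K);\Z)$.
\end{thm}

The manifold $S^3_{-1}(K)$ is an integral homology sphere and the link of a normal surface singularity. The bound on $q$ is sharp for this family, see Lemma \ref{lem:red}. Torsion in Heegaard Floer homology was found by Jabuka and Mark \cite{JM} for products of a surface and a circle; the point of the last assertion is that it occurs for singularity links. Our construction encodes the cells of a complex by sums of integers, in the spirit of Bruns and Herzog \cite{BH}. The work lies in achieving this with semigroups of plane branches.

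\begin{cor}\label{cor:class}
Up to suspension, the indecomposable wedge summands of the spectra $\bS[S_n(\Gamma,k)]$, as $\Gamma$, $k$ and $n$ vary, are exactly the sphere and the Moore spectra of the groups $\Z/p^r$, with $p\geq5$ prime and $r\geq1$.
\end{cor}

Theorem \ref{thm:split} is proved in Section \ref{s:split}. Theorem \ref{thm:tors} is proved independently in Section \ref{s:tors}.

\section{Preliminaries}

\subsection{Cubical complexes and reduction}

\subsubsection{}\label{ss:retract}
Given some conditions on the points of a lattice $\Z^s$, we write $\langle\,\text{conditions}\,\rangle$ for the union of the closed unit cubes all of whose vertices satisfy them. Thus $S_n=\langle\chi_k\leq n\rangle$.

Suppose that $Y$ is defined in this way by inequalities of the form $\sum_jf_j(y_j)\leq a$. Suppose also that there are intervals $I_j$ with integer endpoints such that, in each inequality, $f_j$ is non-increasing to the left of $I_j$ and non-decreasing to the right of it. Pushing each coordinate towards $I_j$ then gives a deformation retraction of $Y$ onto $Y\cap\prod_jI_j$.

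\subsubsection{\bf The Reduction Theorem}\label{ss:reduction}
A subset $\overline{\cV}\subset\cV$ is a set of \emph{bad vertices} if $\Gamma$ becomes rational when the self-intersections at $\overline{\cV}$ are made sufficiently negative. For $x\in\Z_{\geq0}^{\overline{\cV}}$ put
$$
\overline{w}(x):=\min\{\chi(l)\,:\,l\in L,\ l_v=x_v\text{ for all }v\in\overline{\cV}\},
$$
and let $\overline{S}_n:=\langle x\geq0,\ \overline{w}(x)\leq n\rangle$. The Reduction Theorem of \cite{LN} states that $H^*(S_n,\Z)\cong H^*(\overline{S}_n,\Z)$ for all $n$. (In \cite{LN} the weight is written as the value of $\chi$ on a distinguished cycle, which realizes this minimum.)

\subsection{Algebraic knots}\label{ss:knots}
An algebraic knot is the link of an irreducible plane curve singularity. Let $\cM\subset\Z_{\geq0}$ be its semigroup and $\delta$ the number of gaps. For $t\in\Z$ set
$$
H(t):=\#\{s\in\cM\,:\,s<t\},\qquad h(t):=2H(t)-t.
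$$
Then $H$ is non-decreasing and $H(t)-t$ is non-increasing. We extend $h$ linearly to each interval $[t,t+1]$. Its slope there is $+1$ if $t\in\cM$, and $-1$ otherwise.

Let $u$ be the $(-1)$-vertex of the minimal embedded resolution graph, and let $m$ be its multiplicity. All integers $\geq2\delta$ belong to $\cM$, and $m>2\delta$. On the lattice of this graph put $\tau(x):=\min\{\chi(l):l_u=x\}$ for $x\geq0$. By \cite[Section 5]{NR} (see also \cite{LN}) one has
\begin{equation}\label{eq:tau}
\sum_{x\geq0}\big(\tau(x+1)-\tau(x)\big)t^x=\frac{1}{1-t^m}\sum_{s\in\cM}t^s.
\end{equation}
The right hand side is the zeta-function of the graph, reduced to the variable of $u$.

If $p\geq2$, and $\alpha$ is prime to $p$ and sufficiently large, then the $(p,\alpha)$-cable of the knot is algebraic, with semigroup $p\cM+\alpha\Z_{\geq0}$. See \cite{EN} or \cite[4.3.1]{LSz}.

\subsection{Spectra}
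We work in the stable $\infty$-category of spectra with $6$ inverted (cf.\ \cite{Lurie}). All spectra $X$ whose homology we consider are bounded below. We write $\bS$ for the unit, $\EM A$ for Eilenberg--Mac Lane spectra, and $H_*(X)=\pi_*(\EM\Lambda\wedge X)$. A spectrum is \emph{$c$-connective} if $\pi_i=0$ for $i<c$. By the Hurewicz theorem, connectivity and equivalences of bounded below spectra are detected by homology.

The stable homotopy groups of spheres in degrees $1,\dots,6$ have only $2$- and $3$-torsion. Hence there is a fibre sequence
\begin{equation}\label{eq:J}
\bS\longrightarrow\EM\Lambda\longrightarrow J,\qquad\text{where $J$ is $8$-connective.}
\end{equation}

Functors from the poset $\Z^s$ to $\EM\Lambda$-modules form the derived category of $\Z^s$-graded modules over $\Lambda[U_1,\dots,U_s]$. Under this identification Day convolution is the derived tensor product.

\section{Filtrations by Moore spectra and proof of the splitting}\label{s:split}

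In this section we introduce a property of diagrams of spectra which implies that they are determined by their chain complexes. We then verify it by induction along the tree.

\subsection{Diagrams and their width}
Let $\mathcal{Z}$ be the set of cells of the real line, ordered by reverse inclusion. We identify a cell with its vertex set $\{t\}$ or $\{t,t+1\}$. Let $\mathcal{P}$ be the set of pairs $(c,\bn)$ with $c\in\mathcal{Z}$ and $\bn=(n_t)_{t\in c}\in\Z^c$, ordered by
$$
(c,\bn)\leq(c',\bn')\quad\Longleftrightarrow\quad c'\subseteq c\ \text{ and }\ n_t\leq n'_t\ \text{ for all }t\in c'.
$$
A \emph{diagram} is a functor to spectra from one of three posets: a point, $\Z$, or $\mathcal{P}$. Connectivity and homology of diagrams are taken objectwise.

\begin{definition}
A diagram $X$ has \emph{width at most $w$} if there is a sequence of diagrams
$$
\cdots\to F^2\to F^1\to F^0=X,\qquad F^i=0\ \text{ for }i\gg0,
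$$
such that the cofibre $\gr^i$ of $F^{i+1}\to F^i$ is $i$-connective and has no homology above degree $i+w$.
\end{definition}

This filtration runs in the opposite direction to the filtration by skeleta: the pieces of high dimension are the subobjects. Theorem \ref{thm:split} follows from the next two propositions.

\begin{prop}\label{prop:rigid}
If $X$ and $Y$ have width $0$, then every map $\EM\Lambda\wedge X\to\EM\Lambda\wedge Y$ of diagrams of $\EM\Lambda$-modules is induced by a map $X\to Y$.
\end{prop}

\begin{prop}\label{prop:width}
For every $(\Gamma,k)$ the diagram $n\mapsto\bS[S_n]$ has width $0$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:split}]
Part (ii) is immediate, since a homology isomorphism is an equivalence. For (i), let $Y$ be a wedge of spheres and Moore spectra with the same homology as $\bS[S_n]$. Both spectra have width $0$. Their chain complexes are equivalent because $\Lambda$ is a principal ideal domain. So Proposition \ref{prop:rigid}, over a point, gives $\bS[S_n]\simeq Y$.
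\end{proof}

\subsection{Lifting maps and reducing the width}
Everything rests on the following estimate.

\begin{lemma}\label{lem:lift}
Assume that $X$ has no homology above degree $i+3$ and that $Y$ is $i$-connective. Then every map $X\to J\wedge Y$ is null. Hence every map $X\to\EM\Lambda\wedge Y$ lifts to $Y$.
\end{lemma}

\begin{proof}
Suppose that $X$ has no homology above degree $b$ and that $T$ is $a$-connective. We claim that the mapping spectrum $\map(X,T)$ is $(a-b-4)$-connective.

Over a point it is $(a-b-1)$-connective, since $X$ can be built from cells of dimension at most $b+1$. Over $\Z$ it is the fibre of a map
$$
\prod_n\map(X_n,T_n)\longrightarrow\prod_n\map(X_n,T_{n+1}),
$$
so the estimate drops by one. Applying this twice, we get $a-b-3$ over $\Z^2$.

A diagram over $\mathcal{P}$ consists of diagrams $X_c$ over $\Z^c$, together with a map $X_e\to\mathrm{pr}_t^*X_{\{t\}}$ for each edge $e$ and each $t\in e$. Here $\mathrm{pr}_t:\Z^e\to\Z$ is the projection. Therefore $\map(X,T)$ is the fibre of a map
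$$
\prod_c\map(X_c,T_c)\longrightarrow\prod_{t\in e}\map(X_e,\mathrm{pr}_t^*T_{\{t\}}),
$$
and the estimate drops once more. This proves the claim.

Now take $T=J\wedge Y$, $a=i+8$ and $b=i+3$. Then $\map(X,T)$ is $1$-connective. The last assertion follows from (\ref{eq:J}).
\end{proof}

\begin{lemma}\label{lem:moore}
For every diagram $A$ of $\Lambda$-modules there is a $0$-connective diagram of spectra $M(A)$ with $\EM\Lambda\wedge M(A)\simeq\EM A$.
\end{lemma}

\begin{proof}
The computation in Lemma \ref{lem:lift}, applied to $\mathrm{RHom}_\Lambda$, shows that $\mathrm{Ext}^j$ vanishes on diagrams of $\Lambda$-modules for $j>4$. So $A$ has a finite projective resolution. By the Eilenberg swindle it has a finite resolution by free diagrams, that is, by direct sums of representable ones. We use induction on its length.

A free diagram is realized by the corresponding diagram of wedges of spheres. In general there is an exact sequence $0\to A'\to A''\to A\to0$ in which $A''$ is free and $M(A')$ exists. By Lemma \ref{lem:lift}, the map $M(A')\to\EM A'\to\EM A''$ lifts to $M(A'')$. Take $M(A)$ to be the cofibre of the lift.
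\end{proof}

\begin{lemma}\label{lem:thin}
A diagram of width at most $3$ has width $0$.
\end{lemma}

\begin{proof}
Let $F^\bullet$ be a filtration of width at most $w$, where $1\leq w\leq3$. We construct one of width at most $w-1$.

Put $M_i:=\Sigma^iM(H_i(\gr^i))$. By Lemma \ref{lem:lift}, the Postnikov map $\gr^i\to\Sigma^i\EM H_i(\gr^i)=\EM\Lambda\wedge M_i$ lifts to a map $\gr^i\to M_i$, which is an isomorphism on $H_i$. Its fibre $N_i$ has homology only in degrees $i+1,\dots,i+w$.

Let $\widetilde F^0:=F^0$, and let $\widetilde F^{i+1}$ be the fibre of $F^i\to\gr^i\to M_i$. There are maps
$$
\widetilde F^{i+1}\longrightarrow F^i\longrightarrow\widetilde F^i
$$
with cofibres $M_i$ and $N_{i-1}$ respectively, where $N_{-1}=0$. So the cofibre of the composite has homology only in degrees $i,\dots,i+w-1$, as required.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:rigid}]
Choose filtrations of width $0$ on $X$ and $Y$. Then $\EM\Lambda\wedge F^iX$ is the $i$-connective cover of $\EM\Lambda\wedge X$, and similarly for $Y$. Connective covers are functorial, so the given map yields a map of filtered diagrams $F^\bullet X\to\EM\Lambda\wedge F^\bullet Y$. By (\ref{eq:J}) it suffices to show that every map of filtered diagrams $F^\bullet X\to J\wedge F^\bullet Y$ is null.

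The filtered diagram $F^\bullet X$ is a finite iterated extension of the filtered diagrams $G_i^\bullet$, where $G_i^j=\gr^iX$ for $j\leq i$ and $G_i^j=0$ for $j>i$. A map $G_i^\bullet\to J\wedge F^\bullet Y$ is the same as a map $\gr^iX\to J\wedge F^iY$. This is null by Lemma \ref{lem:lift}, because $F^iY$ is $i$-connective.
\end{proof}

\subsection{Induction along the tree}
We need two operations on diagrams over $\mathcal{P}$. The first is Day convolution over each cell:
$$
(X\otimes Y)(c,\bn):=\hocolim_{\bm+\bm'\leq\bn}\ X(c,\bm)\wedge Y(c,\bm'),\qquad \bm,\bm'\in\Z^c.
$$
It is functorial in $c$ by restriction of the indices. The second is associated with an order preserving map $\rho:\mathcal{P}\times\mathcal{Z}\to\mathcal{P}$:
$$
X^\rho(c,\bn):=\hocolim_{e\in\mathcal{Z}}\ X\big(\rho((c,\bn),e)\big).
$$
Both operations are exact in each variable.

\begin{lemma}\label{lem:op}
If $X$ and $Y$ have width $0$, then so do $X\otimes Y$ and $X^\rho$.
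\end{lemma}

\begin{proof}
Filter $X\otimes Y$ by $F^l:=\hocolim_{i+j\geq l}F^iX\otimes F^jY$. Then $\gr^l=\bigvee_{i+j=l}\gr^iX\otimes\gr^jY$ is $l$-connective. Over a cell $c$, its homology in degree $l+s$ is a sum of groups $\mathrm{Tor}_s$ over the ring $\Lambda[U_t:t\in c]$. This ring has global dimension at most $3$, so $X\otimes Y$ has width at most $3$.

A homotopy colimit over $\mathcal{Z}$ is the cofibre of a map from the wedge over the edges to the wedge over the vertices. Hence the filtration $(F^iX)^\rho$ of $X^\rho$ has width at most $1$.

In both cases Lemma \ref{lem:thin} applies.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:width}]
Choose a root of $\Gamma$. For a vertex $v$ let $L_v$ be the sublattice spanned by $v$ and its descendants. Define a diagram of cubical complexes over $\mathcal{P}$ by
$$
A_v(c,\bn):=\big\langle\, l\in L_v\,:\,\chi_k(l)-t\,l_v\leq n_t\ \text{ for all }t\in c\,\big\rangle.
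$$
If $v$ is the root, then $A_v(\{0\},n)=S_n$. So it is enough to show that each $\bS[A_v]$ has width $0$. We may assume this for the children $u_1,\dots,u_r$ of $v$. Put
$$
B(c,\bn):=\Big\langle\,(l^{(j)})_j\in\prod_jL_{u_j}\,:\,\sum_j\big(\chi_k(l^{(j)})-t\,l^{(j)}_{u_j}\big)\leq n_t\ \text{ for all }t\in c\,\Big\rangle.
$$

If $r=0$, each value of $B$ is a point or empty, so $\bS[B]$ has width $0$. Otherwise we claim that the natural map
$$
\bS[A_{u_1}]\otimes\cdots\otimes\bS[A_{u_r}]\longrightarrow\bS[B]
$$
is an equivalence. Fix $c$. A cube $\square_j$ lies in $A_{u_j}(c,\bm)$ if and only if $\bm\geq\mathbf{w}_j$, where $\mathbf{w}_j\in\Z^c$ records the maxima of the defining functions on its vertices. The product $\prod_j\square_j$ lies in $B(c,\bn)$ if and only if $\sum_j\mathbf{w}_j\leq\bn$. In the homotopy colimit this product is indexed by the poset $\{(\bm_j)_j:\bm_j\geq\mathbf{w}_j,\ \sum_j\bm_j\leq\bn\}$. This poset has a least element if $\sum_j\mathbf{w}_j\leq\bn$, and is empty otherwise. The claim follows by induction over skeleta. Applying Lemma \ref{lem:op} to one factor at a time, we find that $\bS[B]$ has width $0$.

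Since $\Gamma$ is a tree,
$$
\chi_k\Big(sE_v+\sum_jl^{(j)}\Big)=\chi_k(sE_v)+\sum_j\big(\chi_k(l^{(j)})-s\,l^{(j)}_{u_j}\big).
$$
Define $\rho((c,\bn),e):=(e,\bm)$, where
$$
m_s:=\min_{t\in c}\,(n_t+ts)-\chi_k(sE_v)\qquad\text{for }s\in e.
$$
This map is order preserving. The part of $A_v(c,\bn)$ lying over the open cell $e$ of the $E_v$-axis is the product of that cell with $B(\rho((c,\bn),e))$. Thus $A_v(c,\bn)$ is a chain of double mapping cylinders, naturally in $(c,\bn)$, and $\bS[A_v]\simeq\bS[B]^\rho$. Lemma \ref{lem:op} completes the induction.
\end{proof}

\section{Torsion for the 3-manifold $S^3_{-1}(K)$}\label{s:tors}

In this section we reduce Theorem \ref{thm:tors} to a statement about semigroups, and prove that statement by iterated cabling.

\subsection{The complexes $X(a,b)$}
Let $K=K_0\#\cdots\#K_\nu$ be a connected sum of algebraic knots. We index the invariants of \ref{ss:knots} by $j$. The plumbing graph $\Gamma$ of $S^3_{-1}(K)$ consists of the embedded resolution graphs of the $K_j$ and one further vertex $v_+$. This vertex is joined to every $u_j$ and has self-intersection $-1-\sum_jm_j$ (cf.\ \cite[4.3.2]{LSz}). The vertices $v_+,u_0,\dots,u_\nu$ form a set of bad vertices (cf.\ \cite{NR,LN}).

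For $y\in\Z^{\nu+1}$ write $|y|:=\sum_jy_j$. For $a,b\in\Z$ define
$$
X(a,b):=\Big\langle\,\sum_jH_j(y_j)\leq a,\quad \sum_jH_j(y_j)-|y|\leq b\,\Big\rangle\subset\R^{\nu+1}.
$$
By \ref{ss:retract}, it deformation retracts onto its intersection with $R:=\prod_j[0,m_j]$. If $a\leq b$, the second inequality is redundant on $R$, so $X(a,b)$ is contractible or empty.

The next lemma is a variant of the computation of N\'emethi and Rom\'an \cite{NR}.

\begin{lemma}\label{lem:red}
For $d\geq2$ one has $\bigoplus_nH_d(S_n,\Z)\cong\bigoplus_{a,b}H_{d-1}(X(a,b),\Z)$. Moreover, $\bH^0$, $\bH^1$ and $\bH^2$ are torsion free.
\end{lemma}

\begin{proof}
We may replace $S_n$ by $\overline{S}_n$, by \ref{ss:reduction}. Denote the coordinate of $v_+$ by $i$ and that of $u_j$ by $x_j$. Then
$$
\overline{w}(i,x)=\chi(iE_{v_+})+\sum_j\big(\tau_j(x_j)-ix_j\big).
$$
Fix $i\geq0$ and write $x_j=im_j+y_j$. The adjunction formula gives
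$$
\overline{w}(i+1,x)-\overline{w}(i,x)=1+i-|y|.
$$
By (\ref{eq:tau}), the increment of $\tau_j(x_j)-ix_j$ from $y_j$ to $y_j+1$ is at most $0$ if $y_j<0$. It equals $H_j(y_j+1)-H_j(y_j)$ if $0\leq y_j<m_j$, and it is at least $1$ if $y_j\geq m_j$.

We apply \ref{ss:retract} twice. First, the slice $Y_i:=\langle\overline{w}(i,\cdot)\leq n\rangle$ is contractible or empty. Second, $Y_i\cap Y_{i+1}$ deformation retracts onto $X(a,b)\cap R$, where
$$
a=n-\overline{w}\big(i,(im_j)_j\big),\qquad b=a-i-1.
$$
As $n$ and $i$ vary, every pair with $a>b$ occurs exactly once.

The complex $\overline{S}_n$ is the union of the slices $\{i\}\times Y_i$ and the cylinders $[i,i+1]\times(Y_i\cap Y_{i+1})$. The Mayer--Vietoris sequence gives the first assertion. It also embeds $H_1(\overline{S}_n)$ into a free group, which gives the second by universal coefficients.
\end{proof}

For the lattice cohomology it is therefore enough to prove the following.

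\begin{prop}\label{prop:X}
Let $W$ be a $d$-dimensional subcomplex of the cube $[0,1]^\nu$, with $d\geq2$. There are algebraic knots $K_0,\dots,K_\nu$ and integers $a,b$ such that the torsion subgroup of $H_{d-1}(W,\Z)$ is a direct summand of $H_{d-1}(X(a,b),\Z)$.
\end{prop}

\subsection{Semigroups of cables}
We first describe some functions which $h$ can imitate on arbitrarily long intervals. Let $\|x\|$ denote the distance from $x\in\R$ to $\Z$.

\begin{definition}
A function $\eta:\R\to\R$ is \emph{$C$-approximable} if for every $T>0$ there are an algebraic knot and an integer $z$ such that
$$
|h(z+t)-h(z)-\eta(t)|\leq C\qquad\text{for all }t\in[-T,T].
$$
\end{definition}

The torus knots $T_{2,2n+1}$ show that the zero function is $1$-approximable.

\begin{lemma}\label{lem:cable}
Let $p\geq3$ be odd. If $\eta$ is $C$-approximable, then both $\eta(t/p)$ and $\eta(t/p)+p\|t/p\|$ are $(C+2)$-approximable.
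\end{lemma}

\begin{proof}
Given $T$, choose a knot and an integer $z$ for $\eta$. Write $p=2\beta+1$ and take the $(p,\alpha)$-cable, with $\alpha$ very large. Since $\alpha\in\cM$, its semigroup is
$$
\cM'=\bigsqcup_{i=0}^{p-1}(i\alpha+p\cM).
$$
Consider an integer $x=\beta\alpha+ps+e$, where $|s-z|\leq T+1$ and $|e|<p$. Determine $i\in[0,p-1]$ by $x\equiv i\alpha\pmod p$. If $e=0$, then $x\in\cM'$ if and only if $s\in\cM$. If $e\neq0$, then $i\neq\beta$, and $(x-i\alpha)/p$ is very large for $i<\beta$ and negative for $i>\beta$. So in this case $x\in\cM'$ if and only if $i<\beta$.

Let $\epsilon_s$ be the slope of $h$ on $[s,s+1]$, and let $h'$ be the function of the cable.

Take $\alpha\equiv2\pmod p$ and $0\leq e<p$. Then $i<\beta$ exactly when $e$ is odd. Starting at $\beta\alpha+ps$, the next $p$ slopes of $h'$ are therefore $\epsilon_s,+1,-1,\dots,+1,-1$. With $z'=\beta\alpha+pz$, it follows that $h'(z'+t)-h'(z')$ differs from $h(z+t/p)-h(z)$ by at most $2$ on $[-T,T]$.

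Take instead $\alpha\equiv1\pmod p$ and $|e|\leq\beta$. Then $i=\beta+e$. Starting at $\beta\alpha+ps-\beta$, the next $p$ slopes of $h'$ are $\beta$ times $+1$, then $\epsilon_s$, then $\beta$ times $-1$. With $z'=\beta\alpha+pz-\beta$, it follows that $h'(z'+t)-h'(z')$ differs from $h(z+t/p)-h(z)+p\|t/p\|$ by at most $2$ on $[-T,T]$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:X}}
The knots $K_1,\dots,K_\nu$ will produce a magnified cubical grid in which all $d$-cells have nearly the same weight. The knot $K_0$ will lower the weight of exactly those $d$-cells which belong to $W$.

\subsubsection{\bf Encoding the cells}
Let $\Omega:=\{-1,0,1,2,3\}^\nu$; it maps bijectively onto $(\Z/5)^\nu$. For $\omega\in\Omega$ let $\dim\omega$ be the number of odd entries. We label a face of $[0,1]^\nu$ by twice its centre, and we let $\mathcal{F}\subset\Omega$ be the set of labels of the $d$-cells of $W$.

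For each $\omega^0\in\mathcal{F}$ take all the $5^\nu$ affine forms
$$
\lambda(\omega)=e_0+\sum_{j=1}^\nu e_j\omega_j,\qquad e_j\in\{0,\dots,4\},\qquad\text{with }\ \lambda(\omega^0)\equiv0\pmod5.
$$
At any other point of $\Omega$ their values are equidistributed modulo $5$. List all these forms, for all $\omega^0$ and with repetitions, as $\lambda_1,\dots,\lambda_r$, with coefficients $e_{lj}$. The mean of $\|i/5\|$ over the residues $i$ is $6/25$. Hence
\begin{equation}\label{eq:g}
g(\omega):=\sum_{l=1}^r\big\|\lambda_l(\omega)/5\big\|=
\begin{cases}
6r/25-6\cdot5^{\nu-2}&\text{if }\omega\in\mathcal{F},\\
6r/25&\text{if }\omega\in\Omega\setminus\mathcal{F}.
\end{cases}
\end{equation}
From now on $O(1)$ denotes a quantity bounded in terms of $\nu$ and $r$ only.

\subsubsection{\bf The model function}
Let $p\equiv1\pmod{10}$ be a large integer. Put
$$
c_j:=\frac{p-1}{5}\sum_{l=1}^re_{lj}\,p^{l-1}\quad(0\leq j\leq\nu),\qquad s_j:=2c_j+1\quad(1\leq j\leq\nu).
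$$
Choose an odd integer $N\geq2\max_js_j$ and set $\theta_j:=Ns_j/2\in\Z+\frac12$. Define
$$
\eta_0(t):=\sum_{l=1}^rp\,\Big\|\frac{t}{Np^l}\Big\|,\qquad
\eta_j(t):=N\,\Big\|\frac{t}{Ns_j}\Big\|\quad(1\leq j\leq\nu).
$$
We get $\eta_0$ from the zero function by applying the second operation of Lemma \ref{lem:cable} $r$ times with parameter $p$, and then the first with parameter $N$. We get $\eta_j$ by applying the second with parameter $N$, and then the first with parameter $s_j$. So $\eta_0$ is $(2r+3)$-approximable and $\eta_j$ is $5$-approximable. These bounds do not depend on $p$ or $N$.

For $t=(t_1,\dots,t_\nu)\in\R^\nu$ put
$$
\xi(t):=Nc_0+\sum_{j=1}^\nu t_j,\qquad\Phi(t):=\eta_0(\xi(t))+\sum_{j=1}^\nu\eta_j(t_j).
$$
The function $\eta_0$ is Lipschitz with constant $2/N\leq1/s_j$, and the slopes of $\eta_j$ are $\pm1/s_j$. Therefore
\begin{equation}\label{eq:mono}
\text{$\Phi$ does not decrease as $t_j$ moves from an even multiple of $\theta_j$ to an adjacent odd one.}
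\end{equation}

For $\omega\in\Omega$ let $t^\omega:=(\omega_j\theta_j)_j$. Then
$$
\frac{\xi(t^\omega)}{N}=\frac{p-1}{5}\sum_{i=1}^r\lambda_i(\omega)\,p^{i-1}+\frac12\sum_j\omega_j.
$$
Divide this by $p^l$. The terms with $i>l$ become integers, the term $i=l$ becomes $\lambda_l(\omega)/5+O(1)/p$, and the rest is $O(1)/p$. Hence
$$
\Phi(t^\omega)=\frac N2\dim\omega+p\,g(\omega)+O(1).
$$
Let $\ell$ be any integer within distance $1$ of $dN/2+p\,(6r/25-1/2)$. For $\omega\in\Omega$ with $\dim\omega=d$, formula (\ref{eq:g}) gives
\begin{equation}\label{eq:gap}
\Phi(t^\omega)\leq\ell-\frac p2+O(1)\ \text{ if }\omega\in\mathcal{F},\qquad
\Phi(t^\omega)\geq\ell+\frac p2+O(1)\ \text{ if }\omega\notin\mathcal{F}.
\end{equation}

\subsubsection{\bf The choice of the knots}
Let $\Pi:=\prod_{j=1}^\nu[-2\theta_j,4\theta_j]$, and let $T$ exceed the absolute values of $\xi$ and of all coordinates on $\Pi$. For $0\leq j\leq\nu$ choose a knot $K_j$ and an integer $z_j$ such that
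$$
\tilde h_j(t):=h_j(z_j+t)-h_j(z_j)=\eta_j(t)+O(1)\qquad\text{on }[-T,T].
$$

The two inequalities defining $X(a,b)$ are together equivalent to
$$
\sum_jh_j(y_j)+\big|\,|y|-(a-b)\,\big|\leq a+b.
$$
Choose $a$ and $b$ with $a-b=\sum_jz_j-Nc_0$ and $a+b=\ell+\sum_jh_j(z_j)$. This is possible because both parities are available for $\ell$. In the coordinates $t_j=y_j-z_j$ we then have
\begin{equation}\label{eq:X}
X(a,b)=\Big\langle\,\tilde h_0(t_0)+|t_0+\xi(t)|+\sum_{j=1}^\nu\tilde h_j(t_j)\leq\ell\,\Big\rangle.
\end{equation}

Let $X'\subset\R^\nu$ be the image of $X(a,b)$ under the projection which forgets $t_0$. Since $H_0(y)$ is non-decreasing and $H_0(y)-y$ is non-increasing, the preimage of each open cube of $X'$ is its product with a compact interval. So the projection is a homology isomorphism.

We claim that there is a constant $C$, depending only on $\nu$ and $r$, such that for every unit cube $\square\subset\Pi$ and every point $t\in\square$
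\begin{equation}\label{eq:sand}
\Phi(t)\leq\ell-C\quad\Longrightarrow\quad\square\subset X'\quad\Longrightarrow\quad\Phi(t)\leq\ell+C.
\end{equation}
Indeed, $\tilde h_0$ is $1$-Lipschitz, so for fixed $t$ the function in (\ref{eq:X}) is minimal at $t_0=-\xi(t)$. This is an integer when $t$ is a vertex. Since $\eta_0$ is even, the minimum equals $\Phi(t)+O(1)$. For fixed $t_0$, the function varies by at most $2\nu$ on $\square$. These facts give (\ref{eq:sand}).

We now fix $p$ so large that (\ref{eq:gap}) gives $\Phi(t^\omega)\leq\ell-C$ in the first case and $\Phi(t^\omega)>\ell+C$ in the second.

\subsubsection{\bf The splitting}
Let $D$ be the chain complex with basis $[0],[2]$ in degree $0$ and $[-1],[1],[3]$ in degree $1$. Its differential is $\partial[i]=[i+1]-[i-1]$, where $[-2]=[4]=0$. Then $D^{\otimes\nu}$ has a basis $\{[\omega]\}_{\omega\in\Omega}$, and $C_*([0,1]^\nu)$ is the subcomplex spanned by the elements with $\omega\in\{0,1,2\}^\nu$.

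Let $\iota:C_*([0,1]^\nu)\to C_*(\R^\nu)$ be the chain map which stretches $[0,1]^\nu$ onto $\prod_j[0,2\theta_j]$ and subdivides it into unit cubes. For $\omega\in\mathcal{F}$, the maximum of $\Phi$ on the support of $\iota[\omega]$ is attained at the centre $t^\omega$, by (\ref{eq:mono}). So (\ref{eq:sand}) gives
$$
\iota\,C_d(W)\subset C_d(X').
$$

Define a chain map $\pi_j:C_*(\R)\to D$ as follows. A vertex $t$ with $|t-i\theta_j|<\theta_j$, $i\in\{0,2\}$, goes to $[i]$. The unit edge containing $i\theta_j$, $i\in\{-1,1,3\}$, goes to $[i]$. All other cells go to zero. Put $\pi:=\bigotimes_j\pi_j$. Then $\pi\iota$ is the inclusion $C_*([0,1]^\nu)\subset D^{\otimes\nu}$.

Let $\square$ be a $d$-cube of $X'$ with $\pi(\square)=\pm[\omega]$. It lies in $\Pi$, and it contains a point $t$ with $t_j=\omega_j\theta_j$ for odd $\omega_j$ and $|t_j-\omega_j\theta_j|<\theta_j$ for even $\omega_j$. By (\ref{eq:mono}) and (\ref{eq:sand}) we have $\Phi(t^\omega)\leq\Phi(t)\leq\ell+C$, so $\omega\in\mathcal{F}$. Thus
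$$
\pi\,C_d(X')\subset C_d(W).
$$

Consequently $\iota$ and $\pi$ induce homomorphisms
$$
\frac{C_{d-1}([0,1]^\nu)}{\partial C_d(W)}\longrightarrow
\frac{C_{d-1}(\R^\nu)}{\partial C_d(X')}\longrightarrow
\frac{(D^{\otimes\nu})_{d-1}}{\partial C_d(W)}.
$$
Their composite is injective with free cokernel, so it is an isomorphism on torsion subgroups. The torsion subgroups of the first two groups are those of $H_{d-1}(W)$ and $H_{d-1}(X')$. Hence the torsion of $H_{d-1}(W)$ is a direct summand of the torsion of $H_{d-1}(X')\cong H_{d-1}(X(a,b))$, and therefore of this finitely generated group itself. \qed

\subsection{Heegaard Floer homology and the end of the proofs}
Since the isomorphism of \cite{Zemke} has coefficients in $\mathbb{F}_2$, we treat the integral Floer homology directly.

\begin{lemma}\label{lem:HF}
If $X(a,b)\neq\emptyset$, then its reduced homology is a direct summand of $HF^+(S^3_{-1}(K);\Z)$.
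\end{lemma}

\begin{proof}
Large positive surgeries on an algebraic knot are L-spaces over $\Z$ \cite{GN,NOSz}. So its complex $CFK^\infty$ is the staircase determined by the semigroup \cite{OSlens,BL}. In our notation this is $C_*([0,m])\otimes\Z[U^{\pm1}]$. The vertex $t$ has bifiltration level $(H(t),H(t)-t+\delta)$, an edge has the coordinatewise maximum of the levels of its ends, and $U$ lowers both levels by one.

This description is valid over $\Z$. Indeed, by the L-space property the homology of the knot complex over the polynomial ring in two variables is a monomial ideal. The staircase is a free resolution of this ideal of length one, so it is homotopy equivalent to the knot complex.

By the K\"unneth formula \cite{OSknot}, $C:=CFK^\infty(K)$ is equivalent to $C_*(R)\otimes\Z[U^{\pm1}]$ with the sum of the bifiltrations. Write $X_{a,b}:=X(a,b)\cap R$, allowing $a$ or $b$ to be $\infty$. As a complex of abelian groups,
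$$
A_s^+:=C\{\max(i,j-s)\geq0\}=\bigoplus_{a\in\Z}C_*(R,X_{a,b}),\qquad\text{where }b=a+s-(\delta_0+\dots+\delta_\nu).
$$

By \cite[Theorem 1.1]{OSint}, $HF^+(S^3_{-1}(K);\Z)$ is the homology of the mapping cone of a map $\bigoplus_sA_s^+\to\bigoplus_sC\{i\geq0\}$. On $A^+_s$ this map is a sum of two maps, which factor through the projections to $C\{i\geq0\}$ and $C\{j\geq s\}$ respectively. On the summand $C_*(R,X_{a,b})$ they factor through $C_*(R,X_{a,\infty})$ and $C_*(R,X_{\infty,b})$.

The complexes $X_{a,\infty}$ and $X_{\infty,b}$ are non-empty, hence contractible by \ref{ss:retract}. So both maps are null-homotopic on $C_*(R,X_{a,b})$, and this summand splits off the mapping cone. Its homology is the reduced homology of $X(a,b)$, shifted by one.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:tors}]
Put $d=q-1$ and take a finite $d$-dimensional simplicial complex with $H_{d-1}=G$, on the vertex set $\{1,\dots,\nu\}$. It is homeomorphic to a subcomplex $W\subset[0,1]^\nu$. Namely, $W$ is the union of the faces lying between the indicator vectors of $\sigma$ and $\sigma'$, for all simplices $\emptyset\neq\sigma\subseteq\sigma'$.

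Choose $K$ by Proposition \ref{prop:X}. By Lemma \ref{lem:red}, $G$ is a direct summand of $\bigoplus_nH_d(S_n,\Z)$, hence of $\bH^{d+1}$ by universal coefficients. By Lemma \ref{lem:HF}, it is a direct summand of $HF^+$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:class}]
A bounded below spectrum with finitely generated total homology is a wedge of spheres and Moore spectra if and only if its Hurewicz map is split surjective. This property passes to wedge summands. So, by Theorem \ref{thm:split}(i), only the listed indecomposables can occur. The sphere occurs whenever $S_n\neq\emptyset$. The Moore spectrum of $\Z/p^r$ occurs by Theorem \ref{thm:tors} combined with Theorem \ref{thm:split}(i).
\end{proof}

\subsection{Question about the primes $2$ and $3$}
Theorem \ref{thm:tors} holds at all primes. The proof of Theorem \ref{thm:split} needs the connectivity in (\ref{eq:J}), which fails at $2$ and $3$, and we do not know whether its conclusion fails there too. The first case to decide is the following.
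\begin{center}\emph{
Is there a plumbing tree for which $Sq^2$, or the mod $3$ operation $P^1$, is non-zero on some $S_n$?}
\end{center}

\end{document}
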